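\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Prime factorization up to elementary equivalence]
{Prime factorization of type $\mathrm{II}_1$ factors\\ up to elementary equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathbb M}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
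\newcommand{\ov}{\mathbin{\overline{\otimes}}}
\newcommand{\om}{\otimes_{\min}}
\newcommand{\II}{\mathrm{II}_1}
\newcommand{\hi}{\hat\imath}

\begin{document}

\begin{abstract}
We show that the unique prime factorization theorem of Ozawa and Popa remains true, for all non-amenable ICC bi-exact groups, when isomorphism of factors is weakened to isomorphism of ultrapowers. In particular, a type $\II$ factor which is elementarily equivalent to the factor of a non-amenable ICC hyperbolic group is prime. Also, if $R\ov L\F_{r_1}\ov\cdots\ov L\F_{r_m}$ and $R\ov L\F_{s_1}\ov\cdots\ov L\F_{s_n}$, with $2\le r_i,s_j\le\infty$, have isomorphic ultrapowers, then $m=n$.
\end{abstract}

\maketitle

\section{Introduction}

Ozawa and Popa proved in \cite{OP} that a tensor product of type $\II$ factors of hyperbolic groups has only the obvious tensor decompositions. Their theorem has been extended to many other factors (see e.g.\ \cite{Pe09,HI,DHI,IM}), most recently by Chifan \cite{Ch} to the factors of exact ICC acylindrically hyperbolic groups. All these results start from an isomorphism between two tensor products. We show here that, for the groups of \cite{OP}, an isomorphism between the \emph{ultrapowers} of the two tensor products is enough. This hypothesis is much weaker, since every type $\II$ factor shares an ultrapower with uncountably many non-isomorphic separable factors \cite{FHS}.

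Let us fix some notation. Factors other than ultraproducts have separable predual, and $R$ is the hyperfinite type $\II$ factor. We write $\CC$ for the class of countable non-amenable ICC groups which are bi-exact in the sense of \cite[Chapter 15]{BO}. It contains the class considered in \cite{OP}, that is, the non-amenable ICC groups which are subgroups of hyperbolic groups or discrete subgroups of connected simple Lie groups of rank one.

Two factors are \emph{elementarily equivalent}, written $M\equiv N$, if $M^\omega\cong N^{\omega'}$ for some ultrafilters $\omega$ and $\omega'$. By the Keisler--Shelah theorem, this means that they have the same first order theory \cite{FHS}. Passing to further ultrapowers, we may and will assume that $\omega$ is countably incomplete, as is every free ultrafilter on $\N$. The letter $k$ always runs over the index set of $\omega$.

Given a decomposition $M=B_1\ov\cdots\ov B_m$ into type $\II$ factors and positive numbers with $t_1\cdots t_m=1$, one has the amplified decomposition $M=B_1^{t_1}\ov\cdots\ov B_m^{t_m}$, which is well defined up to unitary conjugacy \cite[Section 1]{OP}. If the $t_j$ depend on $k$, the algebras $\prod_{k\to\omega}B_j^{t_j(k)}$ are commuting subfactors of $M^\omega$.

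\begin{thm}\label{main1}
Let $\G_1,\ldots,\G_n\in\CC$ and $M=L\G_1\ov\cdots\ov L\G_n$. Let $N=N_1\ov\cdots\ov N_m$ be any tensor product of type $\II$ factors, and let $\sigma\colon N^{\omega'}\to M^\omega$ be an isomorphism. Then there are a partition $\{1,\ldots,n\}=I_1\sqcup\cdots\sqcup I_m$ into non-empty sets, numbers $t_j(k)>0$ with $t_1(k)\cdots t_m(k)=1$, and a unitary $u\in M^\omega$ such that
\[
u\,\sigma(N_j^{\omega'})\,u^*=\prod_{k\to\omega}\Bigl(\overline{\bigotimes}_{i\in I_j}L\G_i\Bigr)^{t_j(k)}\qquad(1\le j\le m).
\]
In particular, $m\le n$.
\end{thm}

For $N=M$ and $\sigma=\mathrm{id}$ one gets back \cite[Theorem 1]{OP}. Indeed, the unit ball of $N_j$ is then uniformly close to that of a conjugate of an amplified subproduct, and \cite[Proposition 12]{OP} turns this into a unitary conjugacy. In general the sequences $t_j(k)$ cannot be chosen bounded, as we show at the end of the paper.

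A factor $R$ may be added on both sides:

\begin{thm}\label{main2}
Let $n\ge0$, $\G_1,\ldots,\G_n\in\CC$ and $M=R\ov L\G_1\ov\cdots\ov L\G_n$. Let $N=N_0\ov N_1\ov\cdots\ov N_m$ be a tensor product of type $\II$ factors with $N_1,\ldots,N_m$ full, and let $\sigma\colon N^{\omega'}\to M^\omega$ be an isomorphism. Then there are a partition $\{1,\ldots,n\}=I_0\sqcup\cdots\sqcup I_m$ with $I_1,\ldots,I_m$ non-empty, numbers $t_j(k)>0$ with $t_0(k)\cdots t_m(k)=1$, and a unitary $u\in M^\omega$ such that the formula of Theorem \ref{main1} holds for $1\le j\le m$ and
\[
u\,\sigma(N_0^{\omega'})\,u^*=\prod_{k\to\omega}\Bigl(R\ov\overline{\bigotimes}_{i\in I_0}L\G_i\Bigr)^{t_0(k)}.
\]
In particular, $m\le n$ and $N_0\equiv R\ov\overline{\bigotimes}_{i\in I_0}L\G_i$.
\end{thm}

The argument of \cite{OP} does not apply directly. The ultrapower of a solid factor contains $R^\omega$, so it is far from solid. Moreover, the algebras $\sigma(N_j^{\omega'})$ are not known in advance to be ultraproducts of subalgebras of $M$. What one sees in a coordinate $k$ is only a finite set $S_k$ of unitaries, which represents a set with spectral gap in $\sigma(N_1^{\omega'})$.

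We proceed as follows. There is a smallest set $I$ such that $S_k$ is asymptotically amenable relative to the subproduct $M_I$. A relative form of the Connes--Haagerup argument places $S_k$ near a conjugate of some amplification $M_I^t$. We fix a tolerance $\delta>0$ and take $t$ nearly minimal among those which approximate $S_k$ within $\delta$. Bi-exactness shows that the infimum is positive. Spectral gap and Popa's intertwining theorem, used in $M^\omega$ itself, then remove the error $\delta$ at the cost of a bounded change in $t$. Finally, minimality of $t$ leaves no room for a relative commutant.

We list three consequences of these theorems.

\begin{cor}\label{prime}
If $\G\in\CC$, then every type $\II$ factor which is elementarily equivalent to $L\G$ is prime.
\end{cor}

\begin{cor}\label{unique}
Let $\G_1,\ldots,\G_n,\Lambda_1,\ldots,\Lambda_m\in\CC$. Suppose that
\[
L\G_1\ov\cdots\ov L\G_n\equiv L\Lambda_1\ov\cdots\ov L\Lambda_m,
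\]
or that this holds after tensoring both sides with $R$. Then $m=n$ and, after reordering, each $L\Lambda_j$ is elementarily equivalent to an ultraproduct of amplifications of $L\G_j$.
\end{cor}

\begin{cor}\label{free}
The factors $(L\F_2)^{\ov n}$, $n\ge1$, and $R\ov(L\F_2)^{\ov n}$, $n\ge0$, are pairwise not elementarily equivalent.
\end{cor}

Both theorems come from a more general statement about subfactors of $M^\omega$. A finite set $S$ of unitaries in a tracial von Neumann algebra $\bM$ has \emph{spectral gap} if, with $Q=S'\cap\bM$, there is $\kappa>0$ such that
\[
\|x-E_Q(x)\|_2\le\kappa\max_{s\in S}\|sx-xs\|_2\qquad(x\in\bM).
\]
For $I\subset\{1,\ldots,n\}$ put $M_I=\overline{\bigotimes}_{i\in I}L\G_i$ and $M_I^c=M_I'\cap M$. If one of these two factors is $\C$, its amplifications are understood to be matrix algebras.

\begin{thm}\label{gap}
Let $M$ be as in Theorem \ref{main1} or Theorem \ref{main2}. Let $S\subset\U(M^\omega)$ be a finite set with spectral gap such that $Q=S'\cap M^\omega$ is a type $\II$ factor. Then there are $I\subset\{1,\ldots,n\}$, numbers $t(k)>0$ and a unitary $u\in M^\omega$ such that
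\[
u(Q'\cap M^\omega)u^*=\prod_{k\to\omega}M_I^{t(k)}
\quad\text{and}\quad
uQu^*=\prod_{k\to\omega}(M_I^c)^{1/t(k)}.
\]
\end{thm}

The relative commutant of a subfactor with property (T) is always the relative commutant of a finite subset with spectral gap \cite{CJ}. So the theorem applies to every such subfactor whose relative commutant is a type $\II$ factor. It also gives a counterpart of the bound in \cite[Theorem 7]{OP}, and a further non-equivalence result.

\begin{cor}\label{emb}
Let $S_1,\ldots,S_m\subset\U(M^\omega)$ be mutually commuting sets, each satisfying the assumptions of Theorem \ref{gap}. If none of them lies in an ultraproduct of matrix subalgebras of $M$, then $m\le n$.
\end{cor}

\begin{cor}\label{matrix}
If $M$ is as in Theorem \ref{main1}, then $M$ is not elementarily equivalent to an ultraproduct of matrix algebras.
\end{cor}

A continuum of theories of type $\II$ factors was found in \cite{BCI}, and full factors with different theories were constructed in \cite{CIK}. The work closest to ours is that of Peterson \cite{Pe26}, who brought deformation/rigidity arguments into ultraproducts. He distinguished the free powers of certain factors up to elementary equivalence, and he proved Corollary \ref{matrix} for free group factors. He also showed that a property (T) subfactor of $(L\F_n)^\omega$ with factorial relative commutant lies in an ultraproduct of matrix algebras. His results use property (T) subfactors, and Theorem \ref{gap} does not need them. His quantitative form of Connes' theorem is the model for Proposition \ref{hyp} below. Theorem \ref{gap} may also be compared with the theorem of Alekseev, Liu and Thom \cite{ALT} that, in a matrix ultraproduct, the commutant of a set with spectral gap is an ultraproduct of subalgebras. Choosing an extremal subalgebra and then correcting the error is in the spirit of Kitaev's work \cite{Ki} on approximate finite dimensional algebras. We have not found Corollary \ref{prime}, or even the statement $L\F_2\not\equiv L\F_2\ov L\F_2$, in the literature.

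We should also say what is not proved. We do not know whether Theorem \ref{main1} holds for the acylindrically hyperbolic groups of \cite{Ch} which are not bi-exact. We do not know whether Theorem \ref{main2} has an analogue in which all the $N_j$ are arbitrary McDuff factors, as they are in \cite[Theorem 2]{OP}. Nor do we settle whether every tensor product of full prime factors has unique prime factorization.

\section{Some Results on Bimodules over Group Factors}

By \cite[Lemma 15.1.4]{BO}, a group $\G$ is bi-exact if and only if $C^*_\lambda\G$ is exact and there is a unital completely positive (u.c.p.) map
\[
\Theta_\G\colon C^*_\lambda\G\om C^*_\rho\G\to\B(\ell_2\G)
\quad\text{with}\quad
\Theta_\G(a\otimes b)-ab\in\K(\ell_2\G)
\]
for all $a$ and $b$. For $\G\in\CC$ the factor $L\G$ is solid, and hence full (\cite{Oz04}, \cite[Theorem 15.1.5]{BO}). We use the following results of Connes \cite[Theorem 2.1 and Corollary 2.3]{Co}. Finite tensor products of full type $\II$ factors are full. If $B$ is a full type $\II$ factor, then $C^*(B,B^\op)\subset\B(L^2(B))$ contains the compact operators, and there are a finite set $S\subset\U(B)$ and $\kappa>0$ such that
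\begin{equation}\label{eqgap}
\|x-E_D(x)\|_2\le\kappa\max_{s\in S}\|sx-xs\|_2
\end{equation}
for every finite factor $D$ and every $x\in B\ov D$.

All bimodules are normal Hilbert bimodules. We write $\prec$ for weak containment and $\HH^\infty$ for $\HH\otimes\ell_2$. A vector $\xi$ in a bimodule over a finite factor $B$ is \emph{subtracial} if $\|x\xi\|\le\|x\|_2$ and $\|\xi x\|\le\|x\|_2$ for all $x\in B$. The next lemma is standard (cf.\ \cite{AD}).

\begin{lem}\label{sub}
Let $\HH\prec\KK$ be $B$-bimodules and let $\zeta\in\HH$ be subtracial. Then there is a net of subtracial vectors $\xi_\alpha\in\KK^\infty$ such that $\langle x\xi_\alpha y,\xi_\alpha\rangle\to\langle x\zeta y,\zeta\rangle$ for all $x,y\in B$.
\end{lem}
\begin{proof}
Weak containment gives such a net, except for subtraciality. Let $h_\alpha,h'_\alpha\in L^1(B)_+$ be the densities of $\langle\,\cdot\,\xi_\alpha,\xi_\alpha\rangle$ and $\langle\xi_\alpha\,\cdot\,,\xi_\alpha\rangle$. They converge weakly to elements $h,h'\le1$. The functionals given by vectors of $\KK^\infty$ form a convex set, so we may assume that the convergence is in norm. Put $c_\alpha=\max(1,h_\alpha)^{-1/2}$ and $c'_\alpha=\max(1,h'_\alpha)^{-1/2}$. Then $c_\alpha\xi_\alpha c'_\alpha$ is subtracial. Moreover,
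\[
\|\xi_\alpha-c_\alpha\xi_\alpha\|^2\le\tau((h_\alpha-1)_+)\le\|h_\alpha-h\|_1\to0,
\]
and likewise on the right.
\end{proof}

It follows that if $\HH\prec\KK$ as $B$-bimodules, then
\begin{equation}\label{eqtens}
L^2(D)\otimes\HH\prec L^2(D)\otimes\KK\quad\text{as $D\ov B$-bimodules}.
\end{equation}
Indeed, the vectors $\hat1\otimes\zeta$ with $\zeta$ subtracial generate the left side. The vectors $\hat1\otimes\xi_\alpha$ are subtracial, so the convergence of their coefficients passes from the algebraic tensor product to $D\ov B$.

For the rest of the paper, $M$ is a type $\II$ factor of the form
\begin{equation}\label{eqM}
M=M_0\ov M_1\ov\cdots\ov M_n,
\end{equation}
where $M_0$ is $\C$ or $R$, and $M_i$ is an amplification of $L\G_i$ with $\G_i\in\CC$ for $i\geq1$. Put $[n]=\{1,\ldots,n\}$ and $\hi=[n]\setminus\{i\}$. For a subfactor $A\subset M$, put $A^c=A'\cap M$. For $I\subset[n]$, put $M_I=\overline{\bigotimes}_{i\in I}M_i$ and
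\[
\KK_I=L^2(M)\otimes_{M_I}L^2(M)=L^2(M_I)\otimes L^2(M_I^c)\otimes L^2(M_I^c).
\]
The bimodule $\KK_I\otimes_M\KK_J$ is a multiple of $\KK_{I\cap J}$. The coarse bimodule of a factor is weakly contained in the trivial one, and $M_0$ is injective. So \eqref{eqtens} gives
\[
\KK_I\prec\KK_J\prec L^2(M)\prec\KK_{[n]}\qquad(I\subset J\subset[n]).
\]

The following is a bimodule form of \cite[Lemma 10 and Proposition 11]{OP}, along the lines of \cite{Oz10}. Bi-exactness will not be used again.

\begin{prop}\label{ao}
Let $I\subset[n]$ and let $\HH\prec L^2(M)$ be an $M$-bimodule with no non-zero $M_I$-central vector. Then $\HH\prec\bigoplus_{i\in I}\KK_{\hi}$.
\end{prop}
\begin{proof}
The statement is invariant under amplification of the $M_i$. So assume that $M_i=L\G_i$ for $0\le i\le n$, with $\G_0$ trivial or amenable ICC.

For $i\in[n]$, let $z_i$ be the projection onto the $M_i$-bimodule generated by the $M_i$-central vectors of $\HH$. This is the isotypic projection of the irreducible bimodule $L^2(M_i)$, so it is central in the von Neumann algebra generated by the two actions of $M_i$. Hence the $z_i$ commute with each other and with both actions of $M$. We may thus assume that $\HH\neq0$ and that there is $J\subset[n]$ with $z_j=0$ for $j\in J$ and $z_j=1$ for $j\notin J$. Put $J'=[n]\setminus J$ and $D=M_0\ov M_J$. Then $\HH=L^2(M_{J'})\otimes\LL$, where $\LL$ is the $D$-bimodule of $M_{J'}$-central vectors. By hypothesis $I\not\subset J'$, so there is $i\in I\cap J$.

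Since $\LL\prec L^2(D)$, we have a representation $\pi$ of $C^*(D,D^\op)$ on $\LL$. Extend it to a u.c.p.\ map $\Pi$ on $\B(L^2(D))$. For $j\in J$, the domain of $\pi$ contains $\K(\ell_2\G_j)\otimes1$. The image under $\pi$ of the rank one projection onto $\C\hat1$ has a range consisting of $M_j$-central vectors, so it is zero. Thus $\pi$ vanishes on $\K(\ell_2\G_j)\otimes1$. This algebra lies in the multiplicative domain of $\Pi$, so $\Pi$ vanishes on every operator $x\otimes y$ with $x\in\K(\ell_2\G_j)$.

Write $D=L\Lambda$ with $\Lambda=\G_0\times\prod_{j\in J}\G_j$. Let $\Theta$ be the tensor product of the maps $\Theta_{\G_j}$, $j\in J$, and of the multiplication map for the amenable group $\G_0$. By the previous paragraph,
\[
\pi(ab)=\Pi(\Theta(a\otimes b))\qquad(a\in C^*_\lambda\Lambda,\ b\in C^*_\rho\Lambda).
\]
So the binormal representation of $D\odot D^\op$ on $\LL$ is min-continuous on $C^*_\lambda\Lambda\odot C^*_\rho\Lambda$. These weakly dense subalgebras are exact, so it is min-continuous on $D\odot D^\op$ \cite[Lemma 9.2.9 and Theorem 9.3.1]{BO}. Thus $\LL$ is weakly contained in the coarse $D$-bimodule, and \eqref{eqtens} gives $\HH\prec\KK_{J'}\prec\KK_{\hi}$.
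\end{proof}

We say that a subfactor $A\subset M$ is \emph{of type $(I,t)$} if $M=A\ov A^c$ and this decomposition is unitarily conjugate to $M_I^t\ov(M_I^c)^{1/t}$. If $M_I=\C$, this means that $A\cong\M_t$. If $M_I^c=\C$, it means that $A^c\cong\M_{1/t}$.

\begin{lem}\label{dim}
Let $A$ be of type $(I,t)$ and let $f$ be a projection of finite rank $d$ on $L^2(M_I)$. Then
\[
\inf\{\|(f\otimes1)\hat b\|^2:b\in\U(A^c)\}\le td .
\]
\end{lem}
\begin{proof}
Put $D=M_I^c$. We work in the basic construction $\langle M,e_D\rangle=\B(L^2(M_I))\ov D$, where $\|(f\otimes1)\hat b\|^2=\Tr(be_Db^*(f\otimes1))$. Let $y$ be the element of minimal norm in the $\|\cdot\|_{2,\Tr}$-closed convex hull of $\{be_Db^*:b\in\U(A^c)\}$. It is positive, commutes with $A^c$ and satisfies $\Tr(y)\le1$.

The $A^c$-$D$-bimodule $L^2(M)$ is a multiple of the irreducible bimodule which implements the amplification $A^c\cong D^{1/t}$. The latter has right dimension $1/t$. So every non-zero spectral projection of $y$ has trace at least $1/t$, and $\|y\|\le t$. Hence $\Tr(y(f\otimes1))\le td$, and the lemma follows.
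\end{proof}

\begin{prop}\label{small}
Let $S\subset\U(M)$ be finite, $I\subset[n]$ and $\delta>0$. Suppose that for arbitrarily small $t$ there is a subfactor $A$ of type $(I,t)$ with $\max_{s\in S}\|s-E_A(s)\|_2\le\delta$. Then there are $i\in I$ and a subtracial vector $\xi\in\KK_{\hi}^\infty$ such that
\[
\|\xi\|^2\ge1/(2n)\quad\text{and}\quad\max_{s\in S}\|s\xi-\xi s\|\le3\delta .
\]
\end{prop}
\begin{proof}
The hypothesis forces $I\ne\emptyset$. By Lemma \ref{dim}, there are unitaries $b_r\in M$, $r\in\N$, such that $\|sb_r-b_rs\|_2\le2\delta$ for $s\in S$ and $\|(f\otimes1)\hat b_r\|\to0$ for every finite rank projection $f$ on $L^2(M_I)$. The second property gives $\|E_{M_I^c}(xb_ry)\|_2\to0$, first for elementary tensors $x,y\in M_I\ov M_I^c$ and then for all $x,y\in M$.

Let $\nu$ be a free ultrafilter on $\N$ and put $\zeta=(b_r)\in M^\nu$. The bimodule $\HH=\overline{M\zeta M}\subset L^2(M^\nu)$ is weakly contained in $L^2(M)$ and orthogonal to $L^2((M_I^c)^\nu)$. By \eqref{eqgap} for the full factor $M_I$, the latter space contains all $M_I$-central vectors of $L^2(M^\nu)$. Proposition \ref{ao} and Lemma \ref{sub} now give a subtracial vector in $\bigoplus_{i\in I}\KK_{\hi}^\infty$ which has squared norm at least $1/2$ and commutes with $S$ up to $3\delta$. Its largest component is the required vector.
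\end{proof}

\section{Some Results on Ultraproducts and Unitary Conjugacy}

In this section $\bM=\prod_{k\to\omega}M(k)$, where each $M(k)$ has the form \eqref{eqM} with $n$ and $M_0$ independent of $k$. We usually omit $k$ from the notation for $M(k)$, $M_I$ and $\KK_I$. Limits are taken along $\omega$, and ``most $k$'' means all $k$ in a set belonging to $\omega$. Since $\omega$ is countably incomplete, we can fix numbers $\e_k>0$ with $\lim\e_k=0$.

For subfactors $A_k\subset M(k)$, the relative commutant of $\prod_\omega A_k$ in $\bM$ is $\prod_\omega A_k^c$. This is because $E_{A_k^c}(x)$ lies in the closed convex hull of the $\U(A_k)$-conjugates of $x$.

We recall Popa's intertwining theorem \cite[Theorem 2.1 and Corollary 2.3]{Po}, which requires no separability. For von Neumann subalgebras $P$ and $A$ of a tracial von Neumann algebra $B$, the following are equivalent, and we then write $P\preceq A$.
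\begin{itemize}
\item There is no net $x_\alpha\in\U(P)$ with $\|E_A(yx_\alpha z)\|_2\to0$ for all $y,z\in B$.
\item $L^2(B)$ contains a non-zero $P$-$A$-subbimodule of finite right dimension.
\item There are projections $e\in P$ and $f\in A$, a normal unital $*$-homomorphism $\theta\colon ePe\to fAf$ and a non-zero partial isometry $v\in eBf$ such that $xv=v\theta(x)$ for all $x\in ePe$.
\end{itemize}

Fix a finite set $S=S^*\subset\U(\bM)$, with unitary representatives $s=(s_k)$. Let $P$ be the von Neumann algebra generated by $S$, and put $Q=P'\cap\bM$. We say that $S$ is \emph{$I$-amenable} if there are subtracial vectors $\xi_k\in\KK_I^\infty$ such that
\[
\lim\|\xi_k\|>0\quad\text{and}\quad\lim\|s_k\xi_k-\xi_ks_k\|=0\quad(s\in S).
\]

\begin{lem}\label{fusion}
If $Q$ is a factor, there is a smallest set $I\subset[n]$ such that $S$ is $I$-amenable.
\end{lem}
\begin{proof}
Lemma \ref{sub}, applied to $\hat1\in L^2(M)\prec\KK_{[n]}$, shows that $S$ is $[n]$-amenable. Let $(\xi_k)$ and $(\eta_k)$ witness $I$-amenability and $J$-amenability. It suffices to show that $S$ is $(I\cap J)$-amenable.

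Define $0\le h_k,h'_k\le1$ by $\tau(h_kx)=\langle\xi_kx,\xi_k\rangle$ and $\tau(h'_kx)=\langle x\eta_k,\eta_k\rangle$. Then $h=(h_k)$ and $h'=(h'_k)$ are non-zero and commute with $S$. As $Q$ is a factor, there is $v=(v_k)\in\U(Q)$ with $\tau(hvh'v^*)>0$. The vectors $\zeta_k=\xi_k\otimes_Mv_k\eta_k\in\KK_{I\cap J}^\infty$ are subtracial, and $\lim\|\zeta_k\|^2=\tau(hvh'v^*)$. Finally,
\[
\|s_k\zeta_k-\zeta_ks_k\|\le\|s_k\xi_k-\xi_ks_k\|+\|s_kv_k-v_ks_k\|_2+\|s_k\eta_k-\eta_ks_k\|\to0 .
\qedhere
\]
\end{proof}

The next lemma replaces a family of approximate intertwiners by a single exact one. It is a Khintchine type argument, and it plays the role of Haagerup's theorem on $\delta$-related tuples \cite{Haa}.

\begin{lem}\label{sample}
Let $\bA=\prod_\omega A_k$ be an ultraproduct of finite factors and let $X\subset\bA\times\bA$ be finite. Suppose that there are subtracial vectors $a_k=(a_{k,j})_j\in L^2(A_k)^\infty$ with $\lim\|a_k\|>0$ and $\lim\|x_ka_k-a_kx'_k\|=0$ for all $(x,x')\in X$. Then there is a non-zero $y\in L^2(\bA)$ with $xy=yx'$ for all $(x,x')\in X$. If all the $a_{k,j}$ are orthogonal to $1$, then so is $y$.
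\end{lem}
\begin{proof}
Fix $k$ with $c=\|a_k\|>0$, and drop it from the notation. Put $Ty=(xy-yx')_{(x,x')\in X}$ and $\gamma^2=\e_k^2+\sum_j\|Ta_j\|^2$. Subtraciality means that $\sum_ja_j^*a_j\le1$ and $\sum_ja_ja_j^*\le1$. Let $y=\sum_jz_ja_j$, where the $z_j$ are independent and uniformly distributed on the unit circle. Then $\mathbb E\|y\|_2^2=c^2$ and $\mathbb E\|Ty\|^2\le\gamma^2$. Expanding finite partial sums and using Fatou's lemma, we also get
\[
\mathbb E\|y\|_4^4\le\tau\Bigl(\bigl(\textstyle\sum_ja_j^*a_j\bigr)^2\Bigr)+\tau\Bigl(\bigl(\sum_ja_ja_j^*\bigr)^2\Bigr)\le2c^2 .
\]
So some value of $y$ satisfies
\[
\|y\|_2^2\ge\frac{c^2}4+\frac14\|y\|_4^4+\frac{c^2}{4\gamma^2}\|Ty\|^2 .
\]
Since $\|y\|_2\le\|y\|_4$, this gives $\|y\|_4\le2$, $\|y\|_2\ge c/2$ and $\|Ty\|\le4\gamma/c$.

The elements $y_k$ chosen in this way are bounded in $L^4$. So they are uniformly $\|\cdot\|_2$-close to their truncations and define a vector of $L^2(\bA)$, which has the required properties.
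\end{proof}

The following is a relative form of the passage from injectivity to hyperfiniteness in \cite{Co} and \cite{Haa}. For $I=\emptyset$, compare \cite{Pe26}.

\begin{prop}\label{hyp}
If $S$ is $I$-amenable, then there are subfactors $A_k$ of type $(I,t_k)$, for some $t_k>0$, such that $P\preceq\prod_\omega A_k$.
\end{prop}
\begin{proof}
If $M_I^c=\C$, take $A_k=M(k)$. Otherwise $D=M_I^c$ is of type $\II$. Let $(\xi_k)$ witness $I$-amenability. We work with a fixed $k$ and drop it from the notation.

The semifinite factor $\mathcal N=M_I\ov\B(L^2(D))\supset M$ acts on $\KK_I^\infty$ and commutes with the right action of $M$. Let $\rho\in L^1(\mathcal N)_+$ be the density of $\psi=\langle\,\cdot\,\xi,\xi\rangle$. Then $\psi|_M\le\tau$. The vectors $\xi s$ and $\xi$ give the same functional on $\mathcal N$, so $\|s\rho s^*-\rho\|_1\le2\|s\xi-\xi s\|$. Consider the projection
\[
q=\bigl(1_{(\lambda,\infty)}(\rho)\bigr)_{\lambda>0}\in\mathcal N\ov L^\infty(0,\infty).
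\]
For the trace given by Lebesgue measure, $\Tr(qx)=\psi(x)$ for all $x\in\mathcal N$. Connes' inequality \cite[Lemma 1.2.6]{Co} and the Powers--St\o rmer inequality give
\begin{equation}\label{eqq}
\begin{split}
\|sqs^*-q\|_2^2&\le\|s\rho^{1/2}s^*-\rho^{1/2}\|_2\,\|s\rho^{1/2}s^*+\rho^{1/2}\|_2\\
&\le2\|s\rho s^*-\rho\|_1^{1/2}.
\end{split}
\end{equation}

Choose a hyperfinite type $\II$ subfactor $R_0\subset D$ and a normal unital trace preserving embedding of $\B(L^2(D))\ov L^\infty(0,\infty)$ into $R_0\ov\B(\ell_2)$. This gives inclusions
\[
\mathcal N\ov L^\infty(0,\infty)\subset M_I\ov R_0\ov\B(\ell_2)\subset M\ov\B(\ell_2).
\]
Let $\pi\colon M\to M\ov\B(\ell_2)$ be the resulting embedding of $M\subset\mathcal N$. Since $\Tr(q)=\|\xi\|^2\le1$, there is a partial isometry $w\in M_I\ov R_0\ov\B(\ell_2)$ with $ww^*=q$ and $w^*w\le1\otimes e_{11}$. For $s\in S$, put $s'=w^*\pi(s)w$, viewed as an element of $M_I\ov R_0$.

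Consider the $M$-bimodule $\HH=L^2(M\ov\B(\ell_2))(1\otimes e_{11})$, with left action $\pi$. It is the tensor product of $L^2(M_I)$ and a $D$-bimodule. On the latter, the left action extends to a normal action of $\B(L^2(D))$ commuting with the right action. Hence $\HH\subset\KK_I^\infty\prec L^2(M)$. The vector $w\in\HH$ has norm $\|\xi\|$. It is subtracial, because $w^*w\le1\otimes e_{11}$ and $\|\pi(x)w\|^2=\psi(x^*x)$. Moreover,
\[
\|\pi(s)w-ws'\|=\|(1-q)\pi(s)q\|_2\le\|\pi(s)q\pi(s)^*-q\|_2 .
\]
By Lemma \ref{sub}, there is a subtracial vector $a\in L^2(M)^\infty$ with $\|a\|\ge\|\xi\|/2$ and $\|sa-as'\|\le\|\pi(s)w-ws'\|+\e_k$ for all $s\in S$. Choose a matrix subalgebra $F\subset R_0$ so large that every $s'$ is within $\e_k$ of $A_k=M_I\otimes F$ in $\|\cdot\|_2$.

Now let $k$ vary. Each $s'=(s'_k)$ lies in $\bA=\prod_\omega A_k$, and $\lim\|s_ka_k-a_ks'_k\|=0$ by \eqref{eqq}. Lemma \ref{sample} gives a non-zero $y\in L^2(\bM)$ with $sy=ys'$ for all $s\in S$. Then $\overline{y\bA}$ is a $P$-$\bA$-bimodule of right dimension at most $1$, so $P\preceq\bA$.
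\end{proof}

We now adapt the proof of \cite[Proposition 12]{OP} to ultraproducts, keeping track of the amplification constant.

\begin{prop}\label{conj}
Let $A_k$ be of type $(I,t_k)$, and put $\bA=\prod_\omega A_k$ and $\bB=\prod_\omega A_k^c$. Suppose that $Q$ and $\bB$ are type $\II$ factors and that $P\preceq\bA$. Then at least one of the following holds.
\begin{enumerate}
\item For every $c>0$ there are $\tilde A_k$ of type $(I,\tilde t_k)$ such that $P\subset\prod_\omega\tilde A_k$ and $\lim\tilde t_k/t_k\le c$.
\item There are $\tilde A_k$ of type $(I,\tilde t_k)$ such that $P\subset\prod_\omega\tilde A_k$ and $P'\cap\prod_\omega\tilde A_k=\C$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\ZZ(P)\subset\ZZ(Q)$, the algebra $P$ is a factor. Take $e$, $f$, $\theta$ and $v$ as in Popa's theorem. Shrinking $e$, we may assume that $\tau(e)=1/\ell$ for an integer $\ell$.

The algebra $D=\theta(ePe)'\cap f\bM f$ contains $v^*v$ and $f\bB$. As $\bB'\cap\bM=\bA$, its center lies in $f\bA f$. So the center valued trace $T$ of $D$ satisfies $T(fb)=\tau(b)f$ for $b\in\bB$. Choose a non-zero projection $z\in\ZZ(D)$ and $0<\gamma<1$ with $T(v^*v)\ge\gamma z$, and put
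\[
D_0=(\theta(ePe)z)'\cap z\bA z .
\]

Let $p\in D_0$ be any non-zero projection. Choose an integer $\ell'$ with $\beta=1/(\ell\ell'\tau(p))\le\gamma$, and a projection $p'\in\bB$ of trace $\beta$. Then $T(pp')\le\beta z\le T(v^*v)$, so $pp'$ is subequivalent to $v^*v$ in $D$. After multiplying $v$ on the right by a partial isometry of $D$, we may assume that $v^*v=pp'$. Now $vv^*\in(ePe)'\cap e\bM e=eQ$. Hence $vv^*=ee'$ for a projection $e'\in Q$, and $\tau(e')=1/\ell'$. Choose unital systems of matrix units $(e_{ij})$ in $P$ and $(e'_{ij})$ in $Q$ with $e_{11}=e$ and $e'_{11}=e'$.

Lift $p$ and $p'$ to projections $p_k\in A_k$ and $p'_k\in A_k^c$. One of $A_k$ and $A_k^c$ is of type $\II$, so we can arrange that $\tau(p_k)\tau(p'_k)=1/(\ell\ell')$. Then we can write
\[
M(k)=p_kA_kp_k\ov p'_kA_k^cp'_k\otimes\M_\ell\otimes\M_{\ell'}.
\]
Here the matrix units $(f_{ij})$ of $\M_\ell$ and $(f'_{ij})$ of $\M_{\ell'}$ satisfy $f_{11}f'_{11}=p_kp'_k$. The subfactor $C_k=p_kA_kp_k\otimes\M_\ell$ is of type $(I,\ell\tau(p_k)t_k)$. The element
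\[
u=\sum_{i,j}e_{i1}e'_{j1}\,v\,f_{1i}f'_{1j}\in\bM
\]
is unitary, and
\[
u^*Pu=\theta(ePe)p\otimes\M_\ell\subset p\bA p\otimes\M_\ell=\textstyle\prod_\omega C_k .
\]
Lift $u$ to unitaries $u_k$ and put $\tilde A_k=u_kC_ku_k^*$. Then $P\subset\prod_\omega\tilde A_k$, the relative commutant of this inclusion is isomorphic to $pD_0p$, and $\lim\tilde t_k/t_k=\ell\tau(p)$.

If $D_0$ has a minimal projection, this gives (2). If it has none, then $\tau(p)$ can be taken arbitrarily small, which gives (1).
\end{proof}

\begin{lem}\label{irr}
Suppose that $M(k)=A_k\ov A_k^c$ and that $P\subset\bA=\prod_\omega A_k$ with $P'\cap\bA=\C$. Then $Q=\prod_\omega A_k^c$.
\end{lem}
\begin{proof}
Clearly $Q$ contains $\prod_\omega A_k^c$. If it is larger, it contains a non-zero element $x=(x_k)$ with $\|x_k\|\le1$ and $E_{A_k^c}(x_k)=0$. An orthonormal basis of $L^2(A_k^c)$ embeds $L^2(M(k))$ into $L^2(A_k)^\infty$ as an $A_k$-bimodule. The images $a_k$ of the $x_k$ are subtracial, their components are orthogonal to $1$, and $\lim\|a_k\|=\|x\|_2$. They asymptotically commute with representatives of $S$ taken in $A_k$. By Lemma \ref{sample}, $L^2(\bA)$ contains a non-zero $P$-central vector orthogonal to $1$. This contradicts $P'\cap\bA=\C$.
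\end{proof}

\section{Proof of the Main Theorems}

We prove Theorem \ref{gap} in the following form, in which the factor may vary with $k$. This is needed for the induction below.

\begin{prop}\label{key}
Let $\bM$, $S$ and $Q$ be as in the previous section. If $S$ has spectral gap and $Q$ is a type $\II$ factor, then there are $I\subset[n]$ and subfactors $A_k$ of type $(I,t_k)$ such that $Q=\prod_\omega A_k^c$ and $Q'\cap\bM=\prod_\omega A_k$.
\end{prop}
\begin{proof}
Let $\kappa$ be a spectral gap constant, and let $I$ be the set given by Lemma \ref{fusion}. For $i\in I$, the set $S$ is not $\hi$-amenable. Since $\omega$ is countably incomplete, a diagonal argument gives $0<\delta\le1/(8\kappa)$ with the following property. For most $k$, there are no $i\in I$ and subtracial $\xi\in\KK_{\hi}^\infty$ with $\|\xi\|^2\ge1/(2n)$ and $\max_{s}\|s_k\xi-\xi s_k\|\le3\delta$.

Let $T_k$ be the set of all $t>0$ for which some $A\subset M(k)$ of type $(I,t)$ satisfies
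\begin{equation}\label{eqnear}
\max_{s\in S}\|s_k-E_A(s_k)\|_2\le\delta .
\end{equation}
For most $k$ this set is non-empty. That is trivial if $M_I^c=\C$, and follows from Propositions \ref{hyp} and \ref{conj} otherwise. By Proposition \ref{small} and the choice of $\delta$, we have $\inf T_k>0$ for most $k$. For these $k$, choose $A_k$ of type $(I,t_k)$ satisfying \eqref{eqnear}, with
\[
t_k\le2\inf T_k .
\]
Put $\bA=\prod_\omega A_k$ and $\bB=\prod_\omega A_k^c$.

The factor $\bB$ is of type $\II$. This is clear unless $M_I^c=\C$, in which case $A_k^c\cong\M_{1/t_k}$. In that case, for each $\ell$, lift a unital copy of $\M_\ell$ in $Q$ to matrix subalgebras of $M(k)$. Their relative commutants show that $1/\ell\in T_k$ for most $k$. Hence $\lim t_k=0$, as required.

Let $b\in\U(\bB)$. By \eqref{eqnear}, $\|sb-bs\|_2\le2\delta$ for all $s\in S$, so $\|b-E_Q(b)\|_2\le2\kappa\delta$. Hence every $x\in\U(P)$ satisfies $\|bxb^*-x\|_2\le4\kappa\delta\le1/2$. Averaging over $b$ gives $\|x-E_\bA(x)\|_2\le1/2$ for all $x\in\U(P)$. Therefore $P\preceq\bA$, and Proposition \ref{conj} applies.

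Its first alternative, with $c=1/3$, would give $\tilde t_k\in T_k$ with $\tilde t_k<t_k/2\le\inf T_k$ for most $k$, which is absurd. So the second alternative holds. By Lemma \ref{irr}, $Q=\prod_\omega\tilde A_k^c$, and then $Q'\cap\bM=\prod_\omega\tilde A_k$.
\end{proof}

We will use two remarks on intertwining. First, for subalgebras $A_k$ and $B_k$ of tracial von Neumann algebras and a unitary $u$ in the ambient ultraproduct,
\begin{equation}\label{eqint}
u\bigl(\textstyle\prod_\omega A_k\bigr)u^*\subset\prod_\omega B_k\ \Longrightarrow\ A_k\preceq B_k\ \text{ for most $k$}.
\end{equation}
Indeed, otherwise we could choose $x_k\in\U(A_k)$ with $\|E_{B_k}(u_kx_ku_k^*)\|_2\le1/2$ for most $k$. This holds for any ultrafilter. Second, if $A$ is diffuse, then $A\not\preceq B$ in $A\ov B$, as any weakly null sequence of unitaries in $A$ shows.

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
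We first show how to split off one factor. Suppose that $\bM=\prod_\omega M(k)$ is identified with $(B\ov D)^{\omega'}$, where $B$ and $D$ are type $\II$ factors and $B$ is full. By \eqref{eqgap}, there is a finite set $S=S^*\subset\U(B)$ which has spectral gap in $\bM$ and whose relative commutant is the type $\II$ factor $D^{\omega'}$. Proposition \ref{key} gives subfactors $A_k$ of type $(I,t_k)$ with
\[
B^{\omega'}=\textstyle\prod_\omega A_k\quad\text{and}\quad D^{\omega'}=\prod_\omega A_k^c .
\]

We claim that $I\ne\emptyset$ and $M_I^c\ne\C$. If $I=\emptyset$, then the matrix algebra $A_k$ is unitarily conjugate to a subalgebra of the type $\II$ factor $A_k^c$. So a unitary of $(B\ov D)^{\omega'}$ conjugates $B^{\omega'}$ into $D^{\omega'}$. By \eqref{eqint} for $\omega'$, this gives $B\preceq D$ in $B\ov D$, which is false. In the same way, $M_I^c=\C$ would give $D\preceq B$.

Consequently $A_k^c\cong(M_I^c)^{1/t_k}$ is again a type $\II$ factor of the form \eqref{eqM}, with index set $[n]\setminus I$. The same argument can therefore be applied to $\prod_\omega A_k^c=D^{\omega'}$.

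In Theorem \ref{main2}, we split off $N_1,\ldots,N_m$ in turn. We obtain decompositions $M=A_{0,k}\ov\cdots\ov A_{m,k}$ with $\sigma(N_j^{\omega'})=\prod_\omega A_{j,k}$. They arise from the given decomposition of $M$ by grouping factors, amplifying and conjugating by unitaries, and this is the assertion.

In Theorem \ref{main1}, the factor $M$ is full. So $M^\omega\cong N^{\omega'}$ has a finite subset with trivial relative commutant. If some $N_j$ had property Gamma, then so would $N$, and every finite subset of $N^{\omega'}$ would commute with a unitary of trace zero. Hence all the $N_j$ are full, and we split off $N_1,\ldots,N_{m-1}$ in turn. The set $I_m$ of remaining indices is non-empty by the claim above.
\end{proof}

\begin{proof}[Proof of the corollaries]
Corollary \ref{prime} is the case $n=1$ of Theorem \ref{main1}. In Corollary \ref{unique}, the theorems give $m\le n$, and $n\le m$ by symmetry. So each $I_j$ with $j\ge1$ is a singleton. Corollary \ref{free} follows in the same way, since a full factor is never elementarily equivalent to a McDuff factor.

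For Corollary \ref{emb}, Theorem \ref{gap} identifies the relative bicommutant of $S_j$ with $\prod_\omega A_{j,k}$, where $A_{j,k}$ is of type $(I_j,t_j(k))$. By hypothesis $I_j\ne\emptyset$. For $j\ne l$ we have $\prod_\omega A_{j,k}\subset\prod_\omega A_{l,k}^c$. By \eqref{eqint}, $A_{j,k}\preceq A_{l,k}^c$ for some $k$, and so $M_{I_j}\preceq M_{I_l}^c$. Since each $M_i$ is diffuse, this forces $I_j\cap I_l=\emptyset$. Thus $m\le n$.

For Corollary \ref{matrix}, suppose that $M^\omega\cong\prod_{\omega'}\M_d$. Replacing $d$ by $r^2$, where $r=\lfloor\sqrt d\rfloor$, does not change the ultraproduct. For large $r$, the algebra $\M_r$ contains a fixed number of unitaries with trivial commutant and a spectral gap constant independent of $r$ \cite{Has}. They give a finite set with spectral gap in $\prod_{\omega'}\M_r\otimes\M_r$ whose relative commutant is $Q=\prod_{\omega'}1\otimes\M_r$. The flip unitary exchanges $Q$ with its own relative commutant. By Theorem \ref{gap} and \eqref{eqint}, some decomposition $M=A\ov A^c$ satisfies both $A\preceq A^c$ and $A^c\preceq A$. This is impossible, because one of the two factors is diffuse.
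\end{proof}

Finally, we show that the dependence of $t_j(k)$ on $k$ cannot be avoided. Suppose that $\prod_\omega A_k=\prod_\omega\tilde A_k$, where these subfactors are of types $(I,t_k)$ and $(I,\tilde t_k)$ with $I\ne\emptyset$ and $M_I^c\ne\C$. Apply Lemma \ref{dim} with $\tilde A_k$ in place of $M_I$ and with $f$ the projection onto $\C\hat1$. It gives
\[
\inf\{\|E_{\tilde A_k^c}(b)\|_2^2:b\in\U(A_k^c)\}\le t_k/\tilde t_k .
\]
The left side tends to $1$. By symmetry, $\lim t_k/\tilde t_k=1$, so the amplification constants are asymptotically unique.

Now take $M=L\F_\infty\ov L\F_\infty$ and let $\omega$ be a free ultrafilter on $\N$. The fundamental group of $L\F_\infty$ is $\mathbb R_+^*$ \cite{Ra}, so there are automorphisms $\sigma_k$ of $M$ which carry the first tensor factor onto its amplification by $k$. For the automorphism $\sigma=(\sigma_k)$ of $M^\omega$, Theorem \ref{main1} therefore holds only with $\lim t_1(k)/k=1$.

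\end{document}
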